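# Lifting fixed points to characteristic zero

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let a group of prime power order act on a smooth scheme of relative dimension $d$ over a discrete valuation ring of mixed characteristic $(0,p)$ and absolute ramification index $e$. We prove that if $ed<p-1$, then every fixed point in the special fibre is a specialization of a fixed point in the generic fibre. The bound is optimal whenever $e$ divides $p-1$. For Shimura varieties of Hodge type and of adjoint abelian type we prove an analogue that holds for all $p$. It implies that their integral canonical models are smooth at every torsion-free level, neat or not.

**Key words**: wild group actions, good reduction, prismatic cohomology, and Shimura varieties.

**MSC 2020**: Primary 14L30, 14F30, 14G20, 11G18, and 14G35.

## 1. Introduction

Let $O$ be a discrete valuation ring whose fraction field $K$ has characteristic $0$ and whose residue field $k$ has characteristic $p>0$. Let $\pi$ be a uniformizer, and define $e$ by $pO=\pi^eO$. Let $Y$ be a smooth, separated $O$-scheme of finite type and of pure relative dimension $d$. If a finite group $P$ acts on $Y$ over $O$, let $Y^P$ be the closed subscheme of fixed points.

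**1.1. Definitions. (a)** The fixed points of $P$ *lift* if $Y^P_K$ is dense in $Y^P$.

**(b)** An action is *free* if no non-trivial element fixes a geometric point.

If $p$ does not divide $|P|$, then the fixed points lift. In general they do not: an action can be free on $Y_K$ without being free on $Y_k$. Then the quotient map of $Y$ is not étale, and the quotient can be singular. We study when this happens.

**1.2. Example.** Let $\zeta$ be a primitive $p$-th root of unity and let $t:=[K(\zeta):K]$. Multiplication by $\zeta$ on $O[\zeta]$ defines a linear action of $\mathbb Z/p\mathbb Z$ on $\mathbb A^t_O$. Let $Y$ be the complement of the zero section. The action on $Y_K$ is free. It has fixed points on $Y_k$, as $\zeta$ is unipotent modulo $\pi$.

If $e$ divides $p-1$ and $K$ is the subfield of $\mathbb Q_p(\zeta)$ of degree $e$, then $ed=et=p-1$. Our main result says that $ed$ cannot be smaller in any example.

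**1.3. Basic Theorem.** *Assume that $ed<p-1$. Then for each action on $Y$ of a finite group $P$ of prime power order, the fixed points of $P$ lift.*

Wild fixed points do occur in this range, for instance on the projective space $\mathbb P^{t-1}_O$ of Example 1.2 when $et=p-1$ and $t\geq2$.

**1.3.1. Corollary.** *Assume that $ed<p-1$, and let $\Gamma$ be any finite group.*

**(a)** *If $\Gamma$ acts on $Y$ and acts freely on $Y_K$, then it acts freely on $Y$. Thus the algebraic space $Y/\Gamma$ is smooth over $O$.*

**(b)** *Suppose that $Y$ is proper, with geometrically connected fibres and relatively ample canonical bundle. Then the quotient of $Y_K$ by any free action of $\Gamma$ has a smooth projective model over $O$.*

Shimura varieties often have dimension larger than $p$, and for them we prove a second result. Let $(G,X)$ be a Shimura datum such that $G$ extends to a reductive group scheme over $\mathbb Z_{(p)}$, also denoted $G$. Let $H_p:=G(\mathbb Z_p)$. Let $\mathcal N$ be the integral canonical model of $\mathrm{Sh}(G,X)/H_p$ at a prime of the reflex field above $p$. It carries a right action of $G(\mathbb A_f^p)$. Let $\mathbb F:=\overline{\mathbb F}_p$.

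A compact, open subgroup $H^p$ of $G(\mathbb A_f^p)$ is called a *torsion-free level* if for all $g\in G(\mathbb A_f)$ the image of $G(\mathbb Q)\cap gH_pH^pg^{-1}$ in $G^{\mathrm{ad}}(\mathbb Q)$ is torsion-free.

**1.4. Theorem.** *Let $p$ be any prime. Assume that $(G,X)$ is either of Hodge type, or adjoint and of abelian type.*

**(a)** *If $a\in G(\mathbb A_f^p)$ has prime power order and fixes a point of $\mathcal N(\mathbb F)$, then it fixes a point of $\mathcal N(\mathbb C)$.*

**(b)** *For each torsion-free level $H^p$, the scheme $\mathcal N/H^p$ is smooth and $\mathcal N$ is a pro-étale cover of it.*

**1.5. On the proofs and literature.** Two special cases of the lifting problem are classical.

- For $d=1$, the Weierstrass preparation theorem gives the answer. Automorphisms of order $p$ of discs and curves are studied in detail in [GM] and [Ra2].
- If $e<p-1$, a non-trivial torsion section of a smooth, separated, commutative group scheme has non-trivial reduction (see [Ra1]). Thus translation by it is free.

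We do not know an earlier sharp criterion for arbitrary actions with $d\geq2$. The existence over $\mathbb Z_p$ of examples as in 1.2, in dimensions divisible by $p-1$, is noted in [Va, Subsect. 1.4].

The proof of the Basic Theorem has three steps. The first is an elementary estimate, of the same kind as the one in [Po], which shows that $P$ acts through an elementary abelian group. The second is the Euler class argument of Smith theory (see [Qu]). If the fixed points do not lift, it produces a class in $H^*(P,\mathbb F_p)$ that survives on the special fibre and dies on the generic fibre. The third step bounds the torsion that this class creates in equivariant prismatic cohomology.

Li and Liu [LL] relate such torsion to the kernel of specialization in étale cohomology, and bound it in terms of the cohomological degree. See also [FKW] for applications of prismatic cohomology to finite covers. The degree of our class is not under control. The point is that the height of Frobenius on equivariant cohomology is at most $d$ in *all* degrees.

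The models $\mathcal N$ are constructed in [Ki1] and [KM], and in the unitary case in [Va]. These works give smoothness for sufficiently small $H^p$. The usual sufficient condition is neatness, a condition on eigenvalues that excludes automorphisms in all characteristics at once. Torsion-freeness is a condition on $G(\mathbb Q)$ only. Automorphisms of points of $\mathcal N(\mathbb F)$ belong to other groups, such as inner forms of $G$.

As in [Va, Thm. 4.3] and [Ki1, Subsect. 3.4], we convert a fixed point into a quasi-isogeny. There the quasi-isogeny is central, and here it is not. We lift it up to isogeny by a theorem of Kisin. We then correct the level at $p$ by placing the lift in an Iwahori subgroup.

Three questions are not settled here. We do not know the optimal bound in the Basic Theorem when $e$ does not divide $p-1$. We do not treat the remaining Shimura data of abelian type. In Theorem 1.4 (a) we do not claim that the given point itself lifts.

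## 2. Complements on group actions and prismatic cohomology

Lemmas 2.1 and 2.2 concern actions on power series rings. Lemma 2.3 supplies the cohomology class we will use. Subsection 2.4 lists the required results of [BS].

In this Section $O$ is complete and $k$ is algebraically closed. Let $R:=O[[x_1,\ldots,x_d]]$, with maximal ideal $\mathfrak m$. Let $C$ be the completion of an algebraic closure of $K$.

**2.1. Lemma.** *If a finite group $P$ of order prime to $p$ acts on the $O$-algebra $R$, then it fixes an $O$-valued point of $\operatorname{Spec}R$.*

*Proof:* The $k[P]$-module $\mathfrak m/(\mathfrak m^2+\pi R)$ lifts to a projective $O[P]$-module $L$. The surjection from $L$ onto it lifts to an equivariant map $L\to\mathfrak m$. The image of a basis of $L$ is a system of coordinates on which $P$ acts linearly. Its origin is fixed. $\square$

**2.2. Lemma.** *If $ed<p-1$, then each finite $p$-group $P$ of $O$-automorphisms of $R$ is elementary abelian.*

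*Proof:* We can assume that $d\geq1$. The group $P$ acts unipotently on $\mathfrak m/(\mathfrak m^2+\pi R)$. So we can choose the coordinates such that for all $\sigma\in P$ and all $i$ we have
$$\sigma(x_i)-x_i\in \pi R+(x_{i+1},\ldots,x_d)+(x_1,\ldots,x_d)^2.\tag{1}$$

Let $c:=1/(2ed)$. Let $w$ be the monomial valuation on $R$ with $w(p)=1$ and $w(x_i)=(d+i-1)c$. We have $w(\pi)=2dc$, $w(x_ix_j)\geq2dc$, and $w(x_i)+c\leq2dc$.

Say that an operator $D$ *gains* $r$ if $w(Df)\geq w(f)+r$ for all $f\in R$. By (1) we have $w(\sigma x_i-x_i)\geq w(x_i)+c$. Applying this to monomials, we see that $\sigma-1$ gains $c$. In particular, $P$ preserves $w$.

For $\sigma,\tau\in P$, the operators
$$\sigma\tau-\tau\sigma=(\sigma-1)(\tau-1)-(\tau-1)(\sigma-1),\qquad \sigma^p-1=\sum_{j=1}^p\binom pj(\sigma-1)^j$$
gain $2c$. Thus the subgroup $\Phi:=\{\rho\in P\mid\rho-1\text{ gains }2c\}$ contains all commutators and all $p$-th powers.

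Suppose that $\Phi$ contains an element $\rho$ of order $p$. Let $D:=\rho-1$, and choose $f$ with $g:=Df\neq0$. Then
$$0=pg+\sum_{1<j<p}\binom pjD^{j-1}g+D^{p-1}g.$$
As $2c(p-1)>1$, each term after the first has valuation greater than $w(g)+1=w(pg)$. This is impossible. So $\Phi$ is trivial. $\square$

**2.3. Lemma.** *Let an elementary abelian $p$-group $P$ act on a $C$-algebra $B$. Assume that the elements $\sigma b-b$, with $\sigma\in P$ and $b\in B$, generate the unit ideal. Then for some $n$ there is a non-zero class $\theta\in H^n(P,\mathbb F_p)$ whose image in*
$$H^n\big(P,R\Gamma_{\text{ét}}(\operatorname{Spec}B,\mathbb F_p)\big)=H^n_{\text{ét}}([\operatorname{Spec}B/P],\mathbb F_p)$$
*is zero.*

*Proof:* Identify $\mu_p(C)$ with $\mathbb F_p$. Each $\sigma b-b$ is a sum of eigenvectors for non-trivial characters of $P$. So there are eigenvectors $b_1,\ldots,b_r$, with non-trivial characters $\chi_1,\ldots,\chi_r$, that generate the unit ideal.

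The tuple $(b_1,\ldots,b_r)$ is a nowhere vanishing section of the corresponding sum of line bundles on $[\operatorname{Spec}B/P]$. Hence the top Chern class of this sum is zero. Up to sign, its reduction modulo $p$ is the image of
$$\theta:=\beta(\chi_1)\cdots\beta(\chi_r)\in H^{2r}(P,\mathbb F_p),$$
where $\beta$ is the Bockstein map. The Bocksteins of a basis of $\operatorname{Hom}(P,\mathbb F_p)$ generate a polynomial subring of $H^*(P,\mathbb F_p)$. Thus $\theta\neq0$. $\square$

**2.4. Prismatic cohomology.** Let $\mathfrak S:=W(k)[[u]]$, with Frobenius lift $\varphi(u)=u^p$. Let $E$ be the Eisenstein polynomial of $\pi$. Then $(\mathfrak S,(E))$ is a prism, $\mathfrak S/E=O$, and $E\equiv u^e$ modulo $p$. The endomorphism $\varphi$ of $\mathfrak S$ is finite and free.

Let $A$ be the $p$-adic completion of a smooth $O$-algebra of relative dimension $d$. Let $\Delta_A$ be its prismatic cohomology relative to $\mathfrak S$. It is a $(p,u)$-complete algebra in the derived $\infty$-category of $\mathfrak S$, with a Frobenius map $F:\varphi^*\Delta_A\to\Delta_A$. We use the following properties, all of which are functorial in $A$ in that category.

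**(i)** The complex $\Delta_A$ is concentrated in degrees $[0,d]$. This follows from the Hodge–Tate comparison [BS, Thm. 6.3].

**(ii)** There is a map $V:\Delta_A\to\varphi^*\Delta_A$ with $V\circ F=E^d$, cf. [BS, Thm. 15.3 and Cor. 15.5]. Its functoriality is visible on the Nygaard filtration (see also [BL, Subsect. 5.1]). Indeed, $F$ identifies $\mathrm{Fil}^d\varphi^*\Delta_A$ with $E^d\Delta_A$, and multiplication by $E^d$ on $\varphi^*\Delta_A$ factors canonically through $\mathrm{Fil}^d$.

**(iii)** Map $\mathfrak S$ to $A_{\inf}=W(O_C^\flat)$ by $u\mapsto[\pi^\flat]$. Then $\Delta_A\widehat\otimes^L_{\mathfrak S}A_{\inf}$ is the prismatic cohomology of $A\widehat\otimes_OO_C$, cf. [BS, Thm. 1.8].

**(iv)** Let $M'$ be the derived reduction modulo $p$ of the complex in (iii), and let $B:=(A\widehat\otimes_OO_C)[1/p]$. Then $R\Gamma_{\text{ét}}(\operatorname{Spec}B,\mathbb F_p)=(M'[1/u])^{\varphi=1}$, cf. [BS, Thm. 9.1].

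## 3. The proof of the Basic Theorem

Subsection 3.1 proves the Basic Theorem, and Subsection 3.2 deduces Corollary 1.3.1.

**3.1. Proof of Theorem 1.3.** Suppose that the fixed points of $P$ do not lift.

**Step 1. Reductions.** The formation of $Y^P$, and of the closure of its generic fibre, commutes with flat extensions of discrete valuation rings. After an extension of ramification index $1$, we can assume that $O$ is complete and $k$ is algebraically closed.

Choose a point $y\in Y^P(k)$ outside the closure of $Y_K^P$. Choose an affine neighbourhood of $y$ that misses this closure. Intersect its translates under $P$, and take the connected component of $y$. We can thus assume that $Y=\operatorname{Spec}A_0$ is integral and $Y_K^P=\emptyset$.

Replace $P$ by its image in $\operatorname{Aut}(Y)$. It then acts faithfully on the completed local ring at $y$. By Lemma 2.1, it is a $p$-group. By Lemma 2.2, it is elementary abelian.

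Let $A$ be the $p$-adic completion of $A_0$, and use the notation of Subsection 2.4. As $Y_K^P=\emptyset$, the elements $\sigma b-b$ generate the unit ideal of $A_0[1/p]$, and so of $B$. Let $\theta\in H^n(P,\mathbb F_p)$ be given by Lemma 2.3. Set
$$M:=\Delta_A\otimes^L_{\mathbb Z}\mathbb F_p,\qquad N:=H^n(P,M).$$
Thus $N$ is a $k[[u]]$-module. Let $\xi\in N$ be the image of $\theta$ under the unit map $\mathbb F_p\to M$.

**Step 2. The class $\xi$ is non-zero.** The map $u\mapsto0$ is a morphism of prisms $(\mathfrak S,(E))\to(W(k),(p))$. Together with $y:A\to k$, it defines an object of the prismatic site of $A$ that is fixed by $P$. Evaluation on this object is a $P$-equivariant map $M\to k$, where $P$ acts trivially on $k$. It sends $\xi$ to
$$\theta\otimes1\in H^n(P,\mathbb F_p)\otimes_{\mathbb F_p}k,$$
which is non-zero.

**Step 3. The class $\xi$ is torsion.** By 2.4 (iv), the unit map $\mathbb F_p\to M'[1/u]$ factors equivariantly through $R\Gamma_{\text{ét}}(\operatorname{Spec}B,\mathbb F_p)$. So $\xi$ maps to zero in $H^n(P,M'[1/u])$. This group equals $H^n(P,M')[1/u]$, as $P$ is finite and $M'$ is bounded below.

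The $k[[u]]$-module $O_C^\flat$ is torsion-free and $u$-adically complete. Lifting a $k$-basis of $O_C^\flat/u$ that contains $1$, we write it as the completion of a free module with $1$ as a basis element. Hence $k[[u]]\to O_C^\flat$ has a $k[[u]]$-linear retraction.

By 2.4 (iii) and the completeness of $M$, the map $M\to M'$ has a $P$-equivariant retraction. So $N$ injects into $H^n(P,M')$, and a power of $u$ kills $\xi$.

**Step 4. The Frobenius estimate.** By Steps 2 and 3, the annihilator of $\xi$ is $(u^m)$ with $m\geq1$. The Frobenius endomorphism of $k[[u]]$ is finite and free. Therefore $H^n(P,\varphi^*M)=\varphi^*N$, and the annihilator of $1\otimes\xi\in\varphi^*N$ is $(u^{pm})$.

The maps $F$ and $V$ are $P$-equivariant. They induce $k[[u]]$-linear maps
$$F:\varphi^*N\to N,\qquad V:N\to\varphi^*N,\qquad\text{with } V\circ F=u^{ed}.$$
As $\xi$ comes from the unit map, we have $F(1\otimes\xi)=\xi$. Thus
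$$u^{m+ed}(1\otimes\xi)=u^mV(\xi)=V(u^m\xi)=0.$$
We get $m+ed\geq pm$, and so $ed\geq(p-1)m\geq p-1$. This contradicts the hypothesis. $\square$

**3.2. Proof of Corollary 1.3.1.** A non-trivial stabilizer of a geometric point of $Y$ contains a subgroup of prime order. By the Basic Theorem, this subgroup has a fixed point in characteristic $0$. This proves (a).

In (b), the geometric special fibre has non-zero plurigenera and so is not ruled. Each automorphism of $Y_K$ preserves the canonical polarization. Thus it extends to $Y$, by [MM, Thm. 2]. By (a), the projective scheme $Y/\Gamma$ is smooth over $O$. $\square$

## 4. Complements on Shimura varieties

Subsections 4.1 to 4.3 state the results on integral canonical models that we need. Lemma 4.4 concerns $p$-adic groups. Let $W:=W(\mathbb F)$ and $L:=W[1/p]$.

**4.1. Models of Hodge type.** Let $(G_1,X_1)$ be of Hodge type, with $G_1$ reductive over $\mathbb Z_{(p)}$. Let $Z$ be the center of $G_1$, and let $\mathcal N_1$ be the integral canonical model. One can choose the symplectic representation, and a $\mathbb Z_{(p)}$-lattice $\Lambda$ in it, such that $G_1$ is the closed subgroup scheme of $\mathbf{GL}_\Lambda$ that fixes a family of tensors. The following hold (see [Ki1, Subsect. 2.3], [KM], and [Ki2, Subsect. 1.3]).

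**(i)** Each geometric point $x$ of $\mathcal N_1$ defines an abelian variety $A_x$ up to prime-to-$p$ isogeny, with an isomorphism $\eta_x$ from $\Lambda\otimes\mathbb A_f^p$ to its rational prime-to-$p$ Tate module. These are compatible with specialization. Translation by $g\in G_1(\mathbb A_f^p)$ replaces $(A_x,\eta_x)$ by $(A_x,\eta_x\circ g)$.

**(ii)** We have $\mathcal N_1(\mathbb C)=G_1(\mathbb Z_{(p)})\backslash(X_1\times G_1(\mathbb A_f^p))$. For $x=[h,g]$, the group $H_1(A_x,\mathbb Z_{(p)})$ is $\Lambda$ with the Hodge structure $h$, and $\eta_x=g$.

**(iii)** For $x\in\mathcal N_1(\mathbb F)$, the covariant Dieudonné module of $A_x$ carries crystalline tensors. With them it is isomorphic to $\Lambda\otimes W$. For each lift of $x$, they correspond to the $p$-adic étale tensors under the crystalline comparison isomorphism.

**4.2. Quasi-isogenies.** For $x\in\mathcal N_1(\mathbb F)$, let $I_x$ be the algebraic group over $\mathbb Q$ of self-quasi-isogenies of $A_x$ that fix the étale and crystalline tensors. It contains $Z_{\mathbb Q}$. Through $\eta_x$ and 4.1 (iii), it has realizations in $G_{1,\mathbb A_f^p}$ and in $G_{1,L}$.

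The next two facts are [Ki2, Cor. 2.3.2] and [Ki2, Thm. 2.2.3 and its proof]. For an account that includes $p=2$, see [KSZ, Sect. 5].

**(i)** The group $I_x$ is connected and reductive. For $l\neq p$, the group $I_{x,\mathbb Q_l}$ is the centralizer in $G_{1,\mathbb Q_l}$ of a sufficiently divisible power of the Frobenius endomorphism of $A_x$.

**(ii)** Let $T$ be a maximal torus of $I_x$. Then there are a point $x'\in\mathcal N_1(\mathbb F)$, a quasi-isogeny $A_x\to A_{x'}$ that respects all the tensors, and a lift $\tilde x$ of $x'$ to characteristic $0$, such that the action of $T$ on $A_{x'}$ lifts to $A_{\tilde x}$ up to isogeny.

**4.3. Adjoint models.** Let $(G,X)$ be adjoint and of abelian type. There is a datum $(G_1,X_1)$ as in 4.1 with adjoint $(G,X)$, and with $G_1^{\mathrm{ad}}=G$ over $\mathbb Z_{(p)}$. Let $G(\mathbb Z_{(p)})^+$ be the intersection of $G(\mathbb Z_{(p)})$ with the identity component of $G(\mathbb R)$. This group acts on $\mathcal N_1$, and on complex points we have $\gamma[h,g]=[\gamma h,\gamma g\gamma^{-1}]$.

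Let $\mathcal N_1^+$ and $\mathcal N^+$ be the neutral connected components over $W$. Let $\mathfrak A$ be the group of those automorphisms $x\mapsto\gamma(x)g$, with $g\in G_1(\mathbb A_f^p)$, that preserve $\mathcal N_1^+$. Such an automorphism induces on $\mathcal N$ the translation by $\gamma^{-1}g^{\mathrm{ad}}$. The construction of $\mathcal N$ gives the following (see [De, Subsects. 2.1 and 2.7], [Ki1, Subsects. 3.3 and 3.4], and [KM]).

**(i)** The group $G(\mathbb A_f^p)$ permutes the connected components of $\mathcal N_W$ transitively.

**(ii)** The stabilizer of $\mathcal N^+$ in $G(\mathbb A_f^p)$ is the image of $\mathfrak A$. The kernel of the map from $\mathfrak A$ to it is profinite, and $\mathcal N^+$ is the quotient of $\mathcal N_1^+$ by this kernel.

**4.4. Lemma.** *Let $G$ be a reductive group scheme over $\mathbb Z_p$, and let $\kappa_G:G(L)\to\pi_1(G)$ be the Kottwitz homomorphism of [Ko, Sect. 7]. If $s\in G(\mathbb Q_p)$ has $p$-power order and $\kappa_G(s)=0$, then $s$ is $G(\mathbb Q_p)$-conjugate to an element of $G(\mathbb Z_p)$.*

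*Proof:* As $s$ has finite order, it fixes a point of the Bruhat–Tits building of $G_{\mathbb Q_p}$. As $\kappa_G(s)=0$, it lies in the parahoric subgroup of this point, cf. [HR, Prop. 3].

Consider the image of $s$ in the reductive quotient of the special fibre of this parahoric. It has $p$-power order, so it lies in a Borel subgroup defined over $\mathbb F_p$. Thus $s$ lies in an Iwahori subgroup. All Iwahori subgroups are conjugate under $G(\mathbb Q_p)$, and $G(\mathbb Z_p)$ contains one of them. $\square$

## 5. The proof of Theorem 1.4

Subsection 5.1 proves part (a), and Subsection 5.2 deduces part (b). In the Hodge type case we set $(G_1,X_1):=(G,X)$. In the adjoint case we take $(G_1,X_1)$ as in 4.3.

**5.1. Proof of (a).** The completed local rings of $\mathcal N_W$ at $\mathbb F$-valued points are power series rings over $W$. If the order of $a$ is prime to $p$, then Lemma 2.1 gives a fixed point in characteristic $0$. So we assume that $a$ has $p$-power order.

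For $x\in\mathcal N_1(\mathbb F)$, let $J_x:=I_x$ in the Hodge type case and $J_x:=I_x/Z_{\mathbb Q}$ in the adjoint case. Its realizations take values in $G$. We first find $x$ and $\delta\in J_x(\mathbb Q)$ such that:

**($*$)** the prime-to-$p$ realization of $\delta$ is $a^{-1}$, and its crystalline realization lies in $G(W)$.

**Step 1. Hodge type.** Let $x$ be fixed by $a$. By 4.1 (i), there is a prime-to-$p$ quasi-isogeny $\delta$ of $A_x$ with $\delta\eta_xa=\eta_x$. Its $l$-adic realization lies in $G(\mathbb Q_l)$ and commutes with a power of Frobenius. So $\delta\in I_x(\mathbb Q)$, by 4.2 (i). It is an automorphism of the Dieudonné module, and thus ($*$) holds.

**Step 2. Adjoint type.** By 4.3 (i), after conjugating $a$ we can assume that it fixes a point of $\mathcal N^+(\mathbb F)$. By 4.3 (ii), there are $x\in\mathcal N_1^+(\mathbb F)$, $\gamma\in G(\mathbb Z_{(p)})^+$, and $g\in G_1(\mathbb A_f^p)$ such that
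$$\gamma(x)g=x,\qquad a=\gamma^{-1}g^{\mathrm{ad}}.\tag{2}$$

Let $U$ be the $\mathbb Z_{(p)}$-module of those $t\in\operatorname{End}(\Lambda)$ that satisfy $ty=\gamma(y)t$ for all points $y$ of $G_1$. Let $\mathcal P\subset G_1$ be the $Z$-torsor of lifts of $\gamma$. Its points with values in a flat $\mathbb Z_{(p)}$-algebra $S$ lie in $U\otimes S$.

Choose a lift of $x$ to $W$, and view it as a complex point $z=[h,g_0]$. Each $t\in U$ is a morphism of Hodge structures $(\Lambda,h)\to(\Lambda,\gamma h)$. So it defines an element of $\operatorname{Hom}(A_z,A_{\gamma(z)})\otimes\mathbb Z_{(p)}$. With respect to $\eta_z$ and $\eta_{\gamma(z)}$, its realization is $\gamma(g_0)^{-1}tg_0=t$.

Reduce this homomorphism modulo $p$, and compose it with the isomorphism $A_{\gamma(x)}\to A_x$ given by (2). We get a linear map
$$U\to\operatorname{End}(A_x)\otimes\mathbb Z_{(p)},\qquad t\mapsto f_t,\qquad\text{with }\ \eta_x^{-1}f_t\eta_x=g^{-1}t.$$

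For $t\in\mathcal P(\overline{\mathbb Q})$, the $l$-adic realization of $f_t$ lies in $G_1$. So $f_t\in I_x(\overline{\mathbb Q})$, by 4.2 (i). Changing $t$ multiplies $f_t$ by a point of $Z$. Thus the image $\delta$ of $f_t$ in $J_x$ does not depend on $t$, and it is therefore rational over $\mathbb Q$. Its prime-to-$p$ realization is $(g^{\mathrm{ad}})^{-1}\gamma=a^{-1}$.

Let $\overline W$ be the valuation ring of an algebraic closure of $L$. As $Z$ is of multiplicative type, there is a point $t\in\mathcal P(\overline W)$. Then $f_t$ lies in $\operatorname{End}(A_x)\otimes\overline W$. It is invertible there, as the same construction applies to $t^{-1}$ in the opposite direction.

Hence the crystalline realization of $f_t$ is an automorphism of $\Lambda\otimes\overline W$ that fixes the tensors, i.e., a point of $G_1(\overline W)$. So the realization of $\delta$ lies in $G(\overline W)\cap G(L)=G(W)$, and ($*$) holds.

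**Step 3. Transfer to $G(\mathbb Q)$.** The element $\delta$ has the same order as $a$. It is therefore semisimple, and it lies in a maximal torus $S$ of $J_x$ defined over $\mathbb Q$. Let $T$ be the inverse image of $S$ in $I_x$.

Apply 4.2 (ii) to $T$, and write $\tilde x=[\tilde h,\tilde g]$. The action of $T$ on $H_1(A_{\tilde x},\mathbb Q)$ fixes the tensors, as it does so $l$-adically. It is thus given by an embedding $T\to G_{1,\mathbb Q}$. This induces an embedding $i:S\to G_{\mathbb Q}$. Let $s:=i(\delta)\in G(\mathbb Q)$.

The torus $T$ acts by morphisms of Hodge structures. So $s$ fixes the image $h_0\in X$ of $\tilde h$.

The quasi-isogeny $A_x\to A_{x'}$ respects the étale tensors. With respect to $\eta_x$ and $\eta_{x'}$, it is therefore an element of $G_1(\mathbb A_f^p)$. By ($*$), there is $c^p\in G(\mathbb A_f^p)$ such that
$$s=c^pa^{-1}(c^p)^{-1}\quad\text{in }G(\mathbb A_f^p).\tag{3}$$

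**Step 4. The level at $p$.** Let $j:S_L\to G_L$ be the crystalline realization at $x$. The comparison isomorphism for $A_{\tilde x}$ is $T$-equivariant and respects the tensors. The same holds for the quasi-isogeny $A_x\to A_{x'}$. So $i_L$ and $j$ are conjugate over a field extension of $L$, and they induce the same map $X_*(S)\to\pi_1(G)$.

The Kottwitz homomorphism is functorial and vanishes on $G(W)$. Thus ($*$) gives
$$\kappa_G(s)=i_*\kappa_S(\delta)=j_*\kappa_S(\delta)=\kappa_G(j(\delta))=0.$$
By Lemma 4.4, there is $c_p\in G(\mathbb Q_p)$ with $s\,c_pH_p=c_pH_p$.

In $\mathcal N(\mathbb C)=G(\mathbb Q)\backslash(X\times G(\mathbb A_f)/H_p)$, formula (3) now gives
$$[h_0,(c_p,c^p)]\,a^{-1}=[h_0,(c_p,sc^p)]=[sh_0,(sc_p,sc^p)]=[h_0,(c_p,c^p)].$$
So $a$ has a fixed point in $\mathcal N(\mathbb C)$. $\square$

**5.2. Proof of (b).** Let $Z_0$ be the group of central elements of $G(\mathbb Q)$ that lie in $H_pH^p$. In both of our cases it is finite. We view it as a subgroup of $H^p$, and it acts trivially on $\mathcal N$.

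Suppose that $a\in H^p$ fixes a point $[h,g]\in\mathcal N(\mathbb C)$. Then there is $s\in G(\mathbb Q)$ with $sh=h$ and $g^{-1}sg\in H_pa$. The image of $s$ in $G^{\mathrm{ad}}(\mathbb R)$ lies both in an arithmetic subgroup and in a compact subgroup, so it has finite order. As the level is torsion-free, $s$ is central. Thus $a\in Z_0$.

Choose a normal, open subgroup $H'$ of $H^p$ so small that it acts freely on $\mathcal N$ and $\mathcal N/H'$ is smooth and quasi-projective. The stabilizer in $H^p$ of a point of $\mathcal N(\mathbb F)$ meets $H'$ trivially, so it is finite. It is therefore generated by elements of prime power order. By (a) and the previous paragraph, these elements lie in $Z_0$.

Hence the finite group $H^p/H'Z_0$ acts freely on both fibres of $\mathcal N/H'$. The morphism $\mathcal N/H'\to\mathcal N/H^p$ is then finite and étale, and (b) follows. $\square$

## References

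[BL] B. Bhatt and J. Lurie, *Absolute prismatic cohomology*, arXiv:2201.06120.

[BS] B. Bhatt and P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. (2) **196** (2022), pp. 1135–1275.

[De] P. Deligne, *Variétés de Shimura: interprétation modulaire, et techniques de construction de modèles canoniques*, Proc. Sympos. Pure Math. **33**, Part 2, pp. 247–289, Amer. Math. Soc., 1979.

[FKW] B. Farb, M. Kisin, and J. Wolfson, *Essential dimension via prismatic cohomology*, Duke Math. J. **173** (2024).

[GM] B. Green and M. Matignon, *Order $p$ automorphisms of the open disc of a $p$-adic field*, J. Amer. Math. Soc. **12** (1999), pp. 269–303.

[HR] T. Haines and M. Rapoport, *On parahoric subgroups*, Adv. Math. **219** (2008), pp. 188–198.

[Ki1] M. Kisin, *Integral models for Shimura varieties of abelian type*, J. Amer. Math. Soc. **23** (2010), pp. 967–1012.

[Ki2] M. Kisin, *Mod $p$ points on Shimura varieties of abelian type*, J. Amer. Math. Soc. **30** (2017), pp. 819–914.

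[KM] W. Kim and K. Madapusi Pera, *2-adic integral canonical models*, Forum Math. Sigma **4** (2016), e28.

[Ko] R. E. Kottwitz, *Isocrystals with additional structure. II*, Compositio Math. **109** (1997), pp. 255–339.

[KSZ] M. Kisin, S. W. Shin, and Y. Zhu, *The stable trace formula for Shimura varieties of abelian type*, arXiv:2110.05381.

[LL] S. Li and T. Liu, *On the $u^\infty$-torsion submodule of prismatic cohomology*, Compos. Math. **159** (2023).

[MM] T. Matsusaka and D. Mumford, *Two fundamental theorems on deformations of polarized varieties*, Amer. J. Math. **86** (1964), pp. 668–684.

[Po] B. Poonen, *$p$-adic interpolation of iterates*, Bull. Lond. Math. Soc. **46** (2014), pp. 525–527.

[Qu] D. Quillen, *The spectrum of an equivariant cohomology ring. I*, Ann. of Math. (2) **94** (1971), pp. 549–572.

[Ra1] M. Raynaud, *Schémas en groupes de type $(p,\ldots,p)$*, Bull. Soc. Math. France **102** (1974), pp. 241–280.

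[Ra2] M. Raynaud, *Spécialisation des revêtements en caractéristique $p>0$*, Ann. Sci. École Norm. Sup. (4) **32** (1999), pp. 87–126.

[Va] A. Vasiu, *Integral canonical models of unitary Shimura varieties*, Asian J. Math. **12** (2008), pp. 151–176.
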